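\documentclass[reqno]{amsart}
\usepackage[scale=0.75, centering, headheight=14pt]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools,stmaryrd}
\usepackage[citecolor=blue,colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand\labelenumi{(\roman{enumi})}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Leb}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\err}{\mathfrak e}
\newcommand{\one}{\mathbf 1}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\diam}{diam}
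\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\divergence}{div}
\allowdisplaybreaks
\numberwithin{equation}{section}

\title[Endpoint stability estimates in transport equations]{Endpoint stability estimates in transport equations without bounds on the divergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a version of the Crippa-De Lellis stability estimate at the endpoint $p=1$, with modulus $|\log\delta|^{-1/2+o(1)}$. It holds for all $BV$ velocity fields, in every dimension, with no assumption on the divergence. In particular, a nearly incompressible flow needs a cost $|\log\eps|^{1/2-o(1)}$ to mix to scale $\eps$. We also obtain propagation of logarithmic regularity, and uniqueness in a class larger than $BV$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The transport equation and its characteristics,
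\begin{equation}\label{eq:Tr}
\partial_t u_t+b_t\cdot\nabla u_t=0,\qquad \dot X_t=b_t(X_t),\qquad\text{in } [0,1]\times\T^d,
\tag{Tr}
\end{equation}
are well posed when $b$ has bounded divergence and is Sobolev or $BV$ in space, by the theorems of DiPerna-Lions \cite{DPL89} and Ambrosio \cite{A04}. Bianchini and Bonicatto \cite{BB20} replaced the bound on the divergence by near incompressibility, and so proved Bressan's compactness conjecture \cite{Br03b}. Their method also applies when the density is only bounded from above, see \cite{ABRV26}.

These results are qualitative. When $\nabla b\in L^1_tL^p_x$ with $p>1$, Crippa and De Lellis \cite{CDL08} showed that an error of size $\delta$ changes the flow by $O(|\log\delta|^{-1})$. Their only other assumption is an upper bound on the transported densities. In the same range, incompressible flows mix at most exponentially fast and propagate logarithmic regularity \cite{CDL08,L18,BN21}. Bru\'e, Colombo, De Philippis and Johansson \cite{BCDJ26} recently derived such regularity from the heat flow and from quantitative differentiation. All these proofs rely on maximal functions or singular integrals. They reach gradients in the Hardy space \cite{HSSS18,BCDJ26}, but not in $L^1$.

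The case $p=1$ is the one in Bressan's mixing problem \cite{Br03a}. He conjectured that a nearly incompressible flow which mixes to scale $\eps$ has $\|\nabla b\|_{L^1}\ge c|\log\eps|$. This holds for shear flows \cite{C23}, but Bou-Rabee and Cooperman \cite{BC26} have disproved it in general, with an example of cost $|\log\eps|/\log|\log\eps|$. The only explicit general lower bound that we know in the literature is due to Huysmans and Said \cite{HS25}. It requires $\divergence b=0$, and bounds $1/\eps$ by a tower of exponentials whose height is exponential in the cost.

In this paper we obtain a power of the logarithm at $p=1$, in the full generality of \cite{CDL08}. Let $d\ge2$, $b\in L^1([0,1];BV(\T^d;\R^d))$ and
\[
K\coloneqq\int_0^1|Db_t|(\T^d)\di t .
\]
A random absolutely continuous curve $X\colon[0,1]\to\R^d$ has \emph{compression} $\Gamma$ if, for every $t$, the law of $X_t$ modulo $\Z^d$ is at most $\Gamma\Leb^d$. A regular Lagrangian flow is the special case in which the probability space is $\T^d$, $X_0(x)=x$ and $\dot X_t=b_t(X_t)$.

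\begin{theorem}\label{thm:main}
Let $X,Y$ be random curves with compression $\Gamma$, defined on the same probability space, and assume that
\begin{equation}\label{eq:HP}
\EE\left[|X_0-Y_0|+\int_0^1\big(|\dot X_t-b_t(X_t)|+|\dot Y_t-b_t(Y_t)|\big)\di t\right]\le\delta\le e^{-3}.
\end{equation}
Then
\begin{equation}\label{eq:main}
\PP\Big(\sup_{t\in[0,1]}|X_t-Y_t|\ge\delta^{1/5}\Big)\le C(d)(1+\Gamma K)\,\omega(\delta),
\qquad
\omega(\delta)\coloneqq\frac{(\log|\log\delta|)^{C(d)}}{|\log\delta|^{1/2}}.
\end{equation}
\end{theorem}

We write $C$ for constants that depend only on $d$, unless other parameters are displayed. Their value can change at each occurrence.

\begin{remark}
Let $X,\bar X$ be regular Lagrangian flows of $b$ and of $\bar b\in L^1$, with compression $\Gamma$. If $\delta=\Gamma\|b-\bar b\|_{L^1}\le e^{-3}$, then \eqref{eq:main} gives
\[
\int_{\T^d}\min\Big\{1,\sup_t|X_t-\bar X_t|\Big\}\di x\le C(1+\Gamma K)\,\omega(\delta).
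\]
Thus, if a sequence of fields is bounded in $L^1_tBV_x$, converges in $L^1$, and has flows with a common compression, then the flows converge at an explicit rate. This is a quantitative form of Bressan's compactness conjecture, with a proof independent of \cite{BB20}.
\end{remark}

The first application is to the mixing problem, in the class in which it was posed.

\begin{theorem}\label{thm:mixing}
Let $b$ be smooth and let its flow satisfy $\Gamma^{-1}\le\det\nabla X_t\le\Gamma$. Let $A=\{0\le x_d<1/2\}$ and $\kappa>0$, and assume that $\kappa|B|\le|B\cap X_1(A)|\le(1-\kappa)|B|$ for every ball $B$ of radius $\eps\le\eps_0(d,\kappa,\Gamma)$. Then
\[
\int_0^1\int_{\T^d}|\nabla b_t|\di x\di t\ge c(d,\kappa,\Gamma)\,\frac{|\log\eps|^{1/2}}{(\log|\log\eps|)^{C(d)}}.
\]
\end{theorem}

Next, fix a smooth radial probability density $\eta$ supported in $B_1$, set $\eta_r=r^{-d}\eta(\cdot/r)$, and define
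\[
\llbracket f\rrbracket_\kappa^2\coloneqq\int_0^{3/4}\|f\ast\eta_\eps-f\|_{L^2}^2\frac{\di\eps}{\eps|\log\eps|^\kappa}.
\]
In \cite[Section 4.3]{BCDJ26}, quantitative differentiation is used to propagate these seminorms for $\kappa\in(1/2,1)$, when $p>1$ and $\divergence b=0$. The same range of $\kappa$ is available at the endpoint.

\begin{theorem}\label{thm:regularity}
Let $X$ be a regular Lagrangian flow of $b$ such that each $X_t$ is invertible and $\Gamma^{-1}\Leb^d\le(X_t)_\#\Leb^d\le\Gamma\Leb^d$. Let $u_t=u_0\circ X_t^{-1}$. Then, for $\kappa\in(1/2,1)$,
\[
\llbracket u_t\rrbracket_\kappa^2\le C(d,\kappa,\Gamma)\big(\llbracket u_0\rrbracket_\kappa^2+(1+K)\|u_0\|_{L^\infty}^2\big).
\]
\end{theorem}

By \cite{A04}, this covers all bounded solutions of \eqref{eq:Tr} when $\divergence b=0$. Finally, the rate in \eqref{eq:main} allows the total variation to be infinite.

\begin{theorem}\label{thm:beyond}
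Let $b\in L^1([0,1]\times\T^d;\R^d)$ and assume that, for some $\alpha\in[0,1/2)$,
\[
\int_0^1\|b_t(\cdot+h)-b_t\|_{L^1}\di t=O\big(|h|\,|\log|h||^\alpha\big)\qquad\text{as }h\to0 .
\]
Then $b$ has at most one regular Lagrangian flow, and $\partial_t\varrho+\divergence(b\varrho)=0$ has at most one bounded nonnegative solution for each initial datum.
\end{theorem}

\begin{remark}
By \cite{BC26}, Theorem~\ref{thm:main} is false with $\omega(\delta)=|\log\delta|^{-1}$. We do not determine the optimal modulus, and we do not claim that the exponent $1/2$ is sharp. Unlike the heat flow argument of \cite{BCDJ26}, our proof uses the full gradient and not only its symmetric part.
\end{remark}

Let us describe the idea. The measure $Db$ can oscillate at every scale, but its direction $Db/|Db|$ is bounded, so the averages of the direction form a bounded martingale. Over $N=|\log\delta|$ scales, a typical increment has size $N^{-1/2}$. Where $Db$ concentrates, the averages are also close to rank one. In suitable linear coordinates the flow is then, up to errors of relative size $N^{-1/2}$, a one-dimensional expansion or contraction. Such a flow can separate two particles, but it cannot bring new mass between them. We use this fact in place of a bound on the divergence.

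Several ingredients have precedents. Anisotropic kernels adapted to Alberti's rank-one theorem \cite{Al93} come from \cite{Bo01,A04}, and the comparison with one-dimensional flows is related to the cylinders of approximate flow in \cite{BB20}. Pigeonholing the oscillation of $Db/|Db|$ over scales appears in \cite{HS25}. Our quantitative rank-one estimate uses the curl-free condition in the spirit of \cite{DPR16}; see \cite{ASW23} for a martingale model. Cylinders that follow a mollified flow are studied in \cite{Y22}, and we use random grids as in \cite{NTV03}.

\section{A martingale adapted to the flow}\label{sec:martingale}

\subsection{Scales and tame curves}

Until Subsection~\ref{subsec:main} we work under the assumptions of Theorem~\ref{thm:main}. Set $N=|\log\delta|$ and $\theta=N^{-1/2}$. We may assume that $N$ is large in terms of $d$ and that $1+\Gamma K\le N^{1/2}$, since otherwise \eqref{eq:main} is trivial.

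Let $H$ be a power of $4$ with $N^{C_0}\le H<4N^{C_0}$, where $C_0=C_0(d)$ is large. \emph{In expressions of the form $N^C$ the exponent never depends on $C_0$.} Hence $N^C/H$ can be made smaller than any fixed power of $1/N$. We write $A\lessapprox A'$ if $A\le C(\log N)^CA'$. Define
\[
r_i=H^{-i},\qquad \rho_i=H^{-1/2}r_i,\qquad n=\Big\lfloor\frac N{4\log H}\Big\rfloor,\qquad \ell=2d+4,\qquad T=H^{-(d+1)(\ell+2)} .
\]
Then $r_n\le\delta^{1/5}$, $r_{2n}\ge\delta^{1/2}$ and $r_{4n}\ge\delta$.

Functions and measures on $\T^d$ are extended periodically, and the difference of two nearby points of $\T^d$ is identified with a small vector. We set
\[
\mu_t=|Db_t|,\qquad \mu=\di t\otimes\mu_t,\qquad Db=P\mu,\qquad b^r_t=b_t\ast\eta_r,\qquad m_r(t,x)=r^{-d}\mu_t(B_r(x)).
\]
Matrices carry the Euclidean norm, so $|P|=1$. For a function $f$ of time, $\|f\|$ is the sum of its supremum norm and its total variation.

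\begin{definition}
A curve $Z$ is \emph{tame} if, for every dyadic $r\in[\delta,1]$,
\[
\int_0^1\Big(\frac{|\dot Z_t-b^r_t(Z_t)|}r+m_r(t,Z_t)\Big)\di t\le N^3 .
\]
\end{definition}

For $Z=X$ or $Z=Y$ this integral has expectation at most $C(1+\Gamma K)$, by \eqref{eq:HP} and $\|b-b^r\|_{L^1}\le Kr$. Therefore $X$ and $Y$ are both tame with probability at least $1-1/N$.

\subsection{Moving boxes}

A \emph{box} of level $i$, with interval $I$ and axis $\gamma$, is a set
\[
Q=\{(t,x):t\in I,\ x-\gamma(t)\in[-r_i/2,r_i/2)^d\}.
\]
We build a random tree of boxes, of levels $0,\dots,3n$. Its root is $[0,1)\times\T^d$, with $\gamma=0$. Let $U_i\in[0,1)$ and $V_i\in[0,1)^d$ be uniform variables, independent of each other and of $(X,Y)$.

Given a box of level $i-1$, let $\tilde\gamma$ be the integral curve of $b^{r_{i-1}}$ that agrees with $\gamma$ at time $\min I$. Define the \emph{clock}
\[
\tau(t)=\int_{\min I}^t m_{(\sqrt d+3)r_{i-1}}(s,\tilde\gamma(s))\di s .
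\]
Cut $I$ into the level sets of $\lfloor\tau/T-U_i\rfloor$, and cut space into the cubes of side $r_i$ centered at $\tilde\gamma(t)+r_i(V_i+\Z^d)$. The resulting boxes that meet the given one are its children. A \emph{cell} is the intersection of a box with all its ancestors. The cells of level $i$ form a finite partition of space-time, which refines the one of level $i-1$.

\begin{lemma}\label{lemma:frozen}
Let $Q$ be a box of level $i\ge1$, with interval $I$ and axis $\gamma$.
\begin{enumerate}
\item $\int_I\mu_t(B_{2r_{i-1}}(\gamma(t)))\di t\le CTr_{i-1}^d$.
\item If a descendant of $Q$ of level at most $i+\ell$ has axis $\gamma'$, then $\gamma'-\gamma$ varies by at most $r_{i+\ell}$ on its interval.
\item If $Z$ is tame and $|Z_t-\gamma(t)|\le r_{i-1}$ for some $t\in I$, then $Z-\gamma$ varies by at most $2N^3r_{i+\ell}$ on $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
We check by induction that $\gamma$ is a translate of the parent's curve $\tilde\gamma$ by at most $\sqrt d\,r_{i-1}$. This is clear for $i=1$. If it holds for $Q$, then (i) follows from the choice of the cuts. For $r_{i+\ell}\le r\le r_{i-1}$, the Poincar\'e inequality gives
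\begin{equation}\label{eq:frozen}
\int_I\sup_{B_{2r_{i-1}}(\gamma(t))}|b^r_t-\dot\gamma(t)|\di t\le Cr_{i-1}(r_{i-1}/r)^d\,T\le r_{i+\ell}.
\end{equation}
So the curve $\tilde\gamma$ of $Q$ stays within $r_{i+\ell}$ of $\gamma$, which proves the claim for the children. Adding these distances, the curves $\tilde\gamma$ of all descendants stay within $Cr_i$ of $\gamma$, and (ii) follows from \eqref{eq:frozen}. For (iii), use \eqref{eq:frozen} and tameness with $r=r_{i+\ell}$.
\end{proof}

A point $(t,x)$ is \emph{good} if two conditions hold for every $1\le i\le3n$. First, $x$ is at distance at least $H^{-1/4}r_i$ from the boundary of the time $t$ section of its box of level $i$. Second, the clock used to construct that box has to advance by at least $T/H$ after time $t$ before its next cut. Conditioning on the previous levels, we see that
\begin{equation}\label{eq:good}
\text{a given point fails to be good with probability at most }CnH^{-1/4}.
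\end{equation}
By Lemma~\ref{lemma:frozen}(ii), the boxes of a good point are nested. In particular they are cells.

\subsection{The martingale}

Let $M_i(t,x)$ be the $\mu$-average of $P$ on the cell of level $i$ that contains $(t,x)$, with $M_i=0$ on null cells. This is a martingale with respect to $\mu$, and $|M_i|\le1$. Denote by $\wedge^2M$ the matrix of $2\times2$ minors of $M$. If $\sigma_1\ge\sigma_2\ge\dots$ are the singular values of $M$, then $\sigma_1\sigma_2\le|{\wedge^2M}|\le C\sigma_1\sigma_2$. We set
\[
q(M)=(|{\wedge^2M}|+\theta^2)^{1/2},\qquad q_i=q(M_i),\qquad \widehat M=(M,q(M)),
\]
and, with $y=\wedge^2M$ and $y'=\wedge^2M'$,
\[
\Delta(M,M')^2=|M-M'|^2+\frac{|y-y'|^2}{|y|+|y-y'|+\theta^2}.
\]
Writing $q=q(M)$ and $\Delta=\Delta(M,M')$, the definitions give
\begin{equation}\label{eq:Delta}
\sigma_2\le q,\qquad|\widehat M-\widehat{M'}|\le C\Delta,\qquad|y-y'|\le q\Delta+\Delta^2 .
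\end{equation}

\begin{lemma}[Square function estimates]\label{lemma:square}
For every increasing sequence of levels $(i_a)$,
\begin{equation}\label{eq:square}
\sum_a\int\Delta(M_{i_a},M_{i_{a+1}})^2\di\mu\le CK\log N .
\end{equation}
Moreover $\int\mathcal V\di\mu\lessapprox K$, where $\mathcal V$ is the pointwise supremum of $\sum_a\diam^2\{\widehat M_i:i\in J_a\}$ over all families of disjoint intervals $J_a\subset[0,3n]$.
\end{lemma}

\begin{proof}
By orthogonality, $\sum_a\int|M_{i_{a+1}}-M_{i_a}|^2\di\mu\le K$. Let $\varphi(y)=\sum_s(s^2+|y|^2)^{1/2}$, with $s$ dyadic in $[\theta^2,1]$. Then $\varphi+|\nabla\varphi|\le C\log N$ on bounded sets. Each term is convex, with Hessian at least $s^2(s^2+|y|^2)^{-3/2}$. Using a term with $s$ comparable to $|y|+|y-y'|+\theta^2$, we get
\[
\frac{|y-y'|^2}{|y|+|y-y'|+\theta^2}\le C\big(\varphi(y')-\varphi(y)-\nabla\varphi(y)\cdot(y'-y)\big).
\]
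Take $M=M_{i_a}$ and $M'=M_{i_{a+1}}$. Up to $O(|M'-M|^2)$, the difference $y'-y$ is linear in $M'-M$, with coefficients that depend on $M$. This linear term integrates to zero, and the values of $\varphi$ telescope. This proves \eqref{eq:square}.

An increment of $\widehat M_i$ inside $J_a$ is a sum of increments over at most $C\log N$ dyadic intervals contained in $J_a$. So $\mathcal V$ is at most $C\log N$ times the sum of the squared increments over all dyadic intervals. It remains to apply \eqref{eq:Delta} and \eqref{eq:square} to each dyadic length.
\end{proof}

Since $b$ has no regularity in time, $P$ need not be close to any $M_i$. However, the difference is invisible along tame curves.

\begin{lemma}\label{lemma:average}
Let $n\le k<2n$ and let $Z,Z'$ be tame. Let $\zeta=Z'+S(Z-Z')+\xi$, where $\xi$ is a fixed vector and $S$ is a fixed matrix with $|S|\le N$. If $f(t)$ vanishes whenever $|Z_t-Z'_t|+|\zeta_t-Z'_t|>r_k$, then
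\[
\left|\int_0^1f(t)\,\big[((P-M_{k+\ell})\mu_t)\ast\eta_{\rho_{k+1}}\big](\zeta_t)\di t\right|\le H^{-1}\|f\|.
\]
\end{lemma}

\begin{proof}
Let $\phi(t,x)=f(t)\eta_{\rho_{k+1}}(\zeta_t-x)$. The integral is at most $2\sum_Q\mu(Q)\osc_Q\phi$, where $Q$ runs over the cells of level $k+\ell$ on which $\phi\not\equiv0$. Apply Lemma~\ref{lemma:frozen}(ii) and (iii) to the ancestor of level $k$ of such a cell. It follows that $Q$ lies within distance $3r_k$ of $Z'$, and that $\zeta_t-x$ varies by at most $CN^4r_{k+\ell}$ on $Q$. Hence, if $I_Q$ is the interval of the box that defines $Q$,
\[
\osc_Q\phi\le CN^4r_{k+\ell}\,\rho_{k+1}^{-d-1}\sup|f|+C\rho_{k+1}^{-d}\osc_{I_Q}f .
\]
By tameness $\sum_Q\mu(Q)\le CN^3r_k^d$. The intervals $I_Q$ that contain a given time are covered by two of them. So the corresponding cells have total mass at most $CTr_{k-1}^d$, by Lemma~\ref{lemma:frozen}(i). The sum is therefore bounded by $C(N^7H^{2d+2-\ell}+TH^{3d})\|f\|$.
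\end{proof}

\subsection{Adapted frames}

\begin{lemma}\label{lemma:frame}
To each matrix $M$ with $|M|\le1$ one can associate a matrix $L$ and a number $\beta\in[-1,1]$ such that $|L^{-1}|\le C$, $|L|\le C/\theta$, $1\le|\det L|\le1/\theta$ and
\[
|LM'L^{-1}-\beta\,e_d\otimes e_d|\le C\big(q(M')+\theta^{-1}|\widehat M-\widehat{M'}|^2\big)\qquad\text{whenever }|M'|\le1 .
\]
\end{lemma}

\begin{proof}
Write $q=q(M)$, $E=M'-M$ and $D=|\widehat M-\widehat{M'}|$. It suffices to obtain the bound $C(q+D+D^2/q)$, because $\theta\le q\le q(M')+D$ and $D\le\theta+D^2/\theta$. If $\sigma_1\le q$, take $L=\mathrm{Id}$ and $\beta=0$.

Otherwise, choose unit vectors with $M\nu=\sigma_1a$ and $M^{\mathsf T}a=\sigma_1\nu$. Let $s=\pm1$ satisfy $s\,a\cdot\nu\ge0$, and set
\[
\lambda=\max\{|a\cdot\nu|,q/\sigma_1\}\in[\theta,1],\qquad\bar a=a+(s\lambda-a\cdot\nu)\nu,\qquad\beta=s\lambda\sigma_1 .
\]
Let $L^{-1}$ map $e_1,\dots,e_{d-1}$ to an orthonormal basis of $\nu^\perp$, and $e_d$ to $\bar a$. Then $|\det L|=1/\lambda$, $|L|\le C/\lambda$ and $L^{-\mathsf T}\nu=s\lambda e_d$. Since $|\bar a-a|\le q/\sigma_1$, we have $|La-e_d|\le Cq/(\sigma_1\lambda)\le C$.

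Denoting orthogonal projections by $\Pi$, decompose
\[
M'=\sigma_1a\otimes\nu+E\nu\otimes\nu+a\otimes\Pi_{\nu^\perp}E^{\mathsf T}a+M'',\qquad M''=\Pi_{a^\perp}M'\Pi_{\nu^\perp}.
\]
After conjugation by $L$, the first term is $\beta\,e_d\otimes e_d+O(q)$ and the next two are $O(|E|)$. The minors of $M'$ that contain the entry $a\cdot M'\nu$ give
\[
\sigma_1|M''|\le C\big(|{\wedge^2M'}|+|E|(\sigma_2+|E|)\big)\le C(q^2+D^2).
\]
Thus $|LM''L^{-1}|\le C\sigma_1|M''|/q\le C(q+D^2/q)$.
\end{proof}

We fix a Borel choice of $(L,\beta)$ and call it the \emph{frame} of $M$.

\section{Two estimates along trajectories}

\subsection{A quantitative rank-one estimate}

The error in Lemma~\ref{lemma:frame} contains the term $q$, which is not a martingale increment. The next proposition shows that
\[
g_i(t,x)\coloneqq\big[(q_i\mu_t)\ast\eta_{\rho_i}\big](x)
\]
can only grow from one scale to the next at the expense of such increments.

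\begin{proposition}\label{prop:rankone}
There are functions $\Omega_i\ge0$, $0\le i\le2n$, with $\Omega_0=g_1$ and the following properties.
\begin{enumerate}
\item The average of $\sum_i\iint\Omega_i\di x\di t$ over the random tree is $\lessapprox KN^{1/2}$.
\item If $i\ge1$, $Z$ is tame, $\zeta=Z+\xi$ with $|\xi|\le r_i$, and $f\ge0$, then
\[
\int_0^1f(t)\,g_{i+1}(t,\zeta_t)\di t\le\int_0^1f(t)\,(g_i+\Omega_i)(t,\zeta_t)\di t+H^{-1}\|f\|.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Set $F_i=\theta+\theta^{-1}\big(\Delta(M_i,M_{i+1})^2+\Delta(M_i,M_{i+\ell})^2\big)$. By \eqref{eq:square},
\begin{equation}\label{eq:sumF}
\sum_{i\le2n}\int F_i\di\mu\lessapprox KN^{1/2}.
\end{equation}
In the first two steps, $Q$ is a box of level $i\ge1$ that is also a cell. We denote its axis by $\gamma$ and the values of $M_i,q_i$ on it by $M,q$. For a function $F$, let $[F]$ be the image of $F\one_Q\mu$ under $(t,x)\mapsto x-\gamma(t)$. This is a measure on the cube of side $r_i$.

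\medskip
\textbf{Step 1.} We claim that there is a symmetric matrix $A$, with eigenvalues in $[\theta,C]$, such that every smooth $\phi$ with compact support in the open cube satisfies
\begin{equation}\label{eq:elliptic}
q\left|\int A\nabla\phi\di[1]\right|\le C\int|A\nabla\phi|\di[F_i]+N^Cr_{i+\ell}\|\nabla^2\phi\|_{L^\infty}\,\mu(Q).
\end{equation}
If $|{\wedge^2M}|\le\theta^2$, then $q\le2F_i$ and we take $A=\mathrm{Id}$. Otherwise $q^2$ is comparable to $\sigma_1\sigma_2$. Choose orthonormal bases of the source and of the target in which $M=\operatorname{diag}(\sigma_1,\dots,\sigma_d)$. Let $\lambda=q/\sigma_1$ and $A=\operatorname{diag}(\lambda,1,\dots,1)$.

Write $M'=M_{i+\ell}$, $E=M'-M$ and $\Delta=\Delta(M,M')$. Since $Db_t$ is a gradient,
\[
\int\partial_j\phi\di[P_{al}]=\int\partial_l\phi\di[P_{aj}]\qquad\text{for all indices }a,j,l.
\]
By Lemma~\ref{lemma:frozen}(ii), replacing $P$ by $M'$ changes each side by at most $Cr_{i+\ell}\|\nabla^2\phi\|_{L^\infty}\mu(Q)$. We omit these errors from the next two formulas. Taking $a=l=1$ and $j\ge2$ gives
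\[
\sigma_1\left|\int\partial_j\phi\di[1]\right|\le C\int|\nabla\phi|\di[\Delta]\le\frac C\lambda\int|A\nabla\phi|\di[\Delta].
\]
Next, the upper left minors of $M'$ and $M$ differ by $\sigma_1E_{22}+\sigma_2E_{11}+O(|E|^2)$. So $\sigma_1|E_{22}|\le C(q\Delta+\Delta^2)$ by \eqref{eq:Delta}. Taking $a=l=2$ and $j=1$ then gives
\[
\sigma_2\left|\int\partial_1\phi\di[1]\right|\le\int|\partial_2\phi|\di[\Delta]+C\int\lambda|\partial_1\phi|\di[\Delta+\Delta^2/q].
\]
Now $\lambda\sigma_1=q$, $\sigma_2$ is comparable to $\lambda q$, and $\Delta+\Delta^2/q\le2F_i$. This proves \eqref{eq:elliptic}.

\medskip
\textbf{Step 2.} Let $\eta^A_s(y)=\eta_s(A^{-1}y)/\det A$, and let $\chi_s$ be the uniform probability density on $A(B_s)$. We have
\[
s\partial_s\eta^A_s=-\sum_j(A\nabla)_j\big((A^{-1}y)_j\eta^A_s\big),\qquad\big|A\nabla\big((A^{-1}y)_j\eta^A_s\big)\big|\le C\chi_s .
\]
Let $\varphi$ be $\eta_{\rho_i}$ or $\eta_{\rho_{i+1}}$. Apply \eqref{eq:elliptic} to translates of $\varphi\ast((A^{-1}y)_j\eta^A_s)$, whose second derivatives are at most $C\theta^{-1}\rho_{i+1}^{-d-1}$. Then integrate in $\di s/s$ from $s_0=r_{i+\ell}$ to $s_1=H^{-1/3}r_i$. At the endpoints,
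\[
|\varphi\ast\eta^A_{s_0}-\varphi|\le Cr_{i+\ell}\,\rho_{i+1}^{-d-1},\qquad
|\varphi\ast\eta^A_{s_1}-\eta^A_{s_1}|\le\frac{C\rho_i}{\theta s_1}\chi_{2s_1}\le\theta\,\eta_{\rho_i}\ast\chi_{3s_1}.
\]
Both choices of $\varphi$ are thus compared with the same kernel $\eta^A_{s_1}$. Using also $q_{i+1}\le q+CF_i$, we obtain
\begin{equation}\label{eq:box}
\eta_{\rho_{i+1}}\ast[q_{i+1}]\le\eta_{\rho_i}\ast[q_i]+\cK_Q\ast[F_i]+N^Cr_{i+\ell}\,\rho_{i+1}^{-d-1}\mu(Q)
\end{equation}
at all points of the cube at distance at least $H^{-1/4}r_i$ from its boundary. Here
\[
\cK_Q=C\Big(\eta_{\rho_{i+1}}+\eta_{\rho_i}\ast\chi_{3s_1}+\int_{s_0}^{s_1}(\eta_{\rho_i}+\eta_{\rho_{i+1}})\ast\chi_s\frac{\di s}s\Big)
\]
satisfies $\|\cK_Q\|_{L^1}\lessapprox1$, $\cK_Q\lessapprox\rho_{i+1}^{-d}$ and $|\nabla\cK_Q|\lessapprox\rho_{i+1}^{-d-1}$.

\medskip
\textbf{Step 3.} For $i\ge1$ define
\[
\Omega_i=\sum_Q\cK_Q\ast(F_i\one_Q\mu_t)+g_{i+1}\one_{\{\text{not good}\}},
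\]
with $Q$ as above. Property (i) follows from \eqref{eq:sumF}, \eqref{eq:good} and $g_{i+1}\le C\mu_t\ast\eta_{\rho_{i+1}}$.

For (ii), consider the boxes $Q$ of level $i$ of those points $(t,\zeta_t)$ that are good. They are cells, and $\zeta-\gamma$ varies by at most $2N^3r_{i+\ell}$ on $I_Q$. So $\zeta$ stays inside $Q$ throughout $I_Q$. The intervals $I_Q$ are therefore disjoint, and $\sum_Q\mu(Q)\le CN^3r_i^d$ by tameness. Outside these intervals, $g_{i+1}\le\Omega_i$ along $\zeta$.

On $I_Q$ we replace $f$ and $\zeta-\gamma$ by their values at a good time, and apply \eqref{eq:box}. Since $F_i\le C/\theta$ and $\mu(Q)\le CTr_{i-1}^d$, the total error is at most
\[
N^C\sum_Q\Big(r_{i+\ell}\,\rho_{i+1}^{-d-1}\mu(Q)\sup f+\rho_{i+1}^{-d}\,Tr_{i-1}^d\osc_{I_Q}f\Big)\le N^CH^{-2}\|f\|.\qedhere
\]
\end{proof}

\subsection{Almost one-dimensional flows}\label{subsec:oneD}

In this subsection we fix the tree, a level $n\le k<2n$, a matrix $M$ with frame $(L,\beta)$, and a realization of $(X,Y)$ in which both curves are tame. We use the moving coordinates
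\[
y=(y',y_d)=\frac{L(x-X_t)}{\rho_k},\qquad z=(z',z_d)=\frac{L(Y_t-X_t)}{\rho_k},\qquad\text{and set}\quad v=\frac{\Gamma\rho_k^d}{|\det L|}.
\]
Let $Z$ be an independent copy of the random curve $X$, and let $\EE_*$ denote expectation over $Z$, restricted to the event that $Z$ is tame. In the region $\{|y|\le3N\}$, the law of $y(Z_t)$ has density at most $v$.

Define $m=\mu_t\ast\eta_{\rho_{k+1}}\ge0$ and
\begin{equation}\label{eq:err}
\err=g_{k+1}+\theta^{-1}\Big[\big(|\widehat M-\widehat M_{k+\ell}|^2+|\widehat M_{k+1}-\widehat M_{k+\ell}|^2\big)\mu_t\Big]\ast\eta_{\rho_{k+1}} .
\end{equation}
We regard both as functions of $(t,y)$. By Lemma~\ref{lemma:frame},
\begin{equation}\label{eq:almost1D}
\big|L\big[(M_{k+\ell}\mu_t)\ast\eta_{\rho_{k+1}}\big]L^{-1}-\beta m\,e_d\otimes e_d\big|\le C\err,\qquad\theta m\le\err\le C\theta^{-1}m .
\end{equation}

We need cutoffs that dominate their own gradient. Let $p=\lceil\log H\rceil$ and $w(s)=(1-s^2/p^2)_+^p$. Set $\psi(s)=w(s_+)$, and $w(y)=\prod_iw(y_i)$ for vectors. The function $w$ is log-concave, is at least $1/2$ on $B_4$, and satisfies $|\nabla w|\le C(w+e^{-p})$. Define
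\begin{gather*}
\Phi^\pm_t(y)=w(y')\,\psi(\mp y_d)\,\psi(\pm(y_d-z_d)),\qquad\Phi_t=\Phi^+_t+\Phi^-_t,\\
R(y)=\sum_aa^{1-d}w(y/a),\qquad\Psi_t(y)=\Phi_t(y)+R(y)+R(y-z),
\end{gather*}
where $a$ runs over the dyadic numbers in $[N^{-5},1]$. The function $\Phi_t$ describes the column between $X_t$ and $Y_t$. Indeed, if $D(y)$ is the distance from $y_d$ to the interval with endpoints $0$ and $z_d$, then
\begin{equation}\label{eq:column}
w(y')w(D(y))\le\Phi_t(y)\le2w(y')w(D(y)).
\end{equation}
Finally, the error accumulated on a time interval $J$ is
\[
\cE(J)=\int_J\int\Psi_t\,\err\di y\di t .
\]

\begin{proposition}\label{prop:oneD}
There is $c_0=(\log N)^{-C}$ with the following property. Let $J$ be a closed interval such that $|z|\le1$ at time $\min J$ and $\cE(J)\le c_0$. Then:
\begin{enumerate}
\item $|z|\le N/2$ on $J$, so that $\Psi_t$ is supported in $\{|y|\le N\}$;
\item $\EE_*\Psi_t(y(Z_t))\lessapprox v$ for all $t\in J$;
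\item for all random times $t_0\le\dots\le t_{2n}$ in $J$,
\[
\EE_*\sum_{a=1}^{2n}\big|\Psi_{t_a}(y(Z_{t_a}))-\Psi_{t_{a-1}}(y(Z_{t_{a-1}}))\big|\lessapprox v .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The inequalities
\begin{equation}\label{eq:bootstrap}
|z'|\le2,\qquad|z_d|\le N/3,\qquad\EE_*\Phi_t(y(Z_t))\le p^{d+1}v
\end{equation}
are strict at time $\min J$. By continuity we may assume that they hold on $J$, provided we show that they remain strict. We write $\cE=\cE(J)$.

\medskip
\textbf{Step 1: Negligible terms.}
Let $r$ be dyadic and comparable to $N^{-4}\rho_k$. For a tame curve $Z$, compare $\dot Z$ and $\dot X$ with $b^r$. As long as $|y(Z_t)|\le3N$, this gives
\[
\Big|\frac{\di}{\di t}y(Z_t)\Big|\le N^Cm_{N^2\rho_k}(t,X_t)+d_Z(t),\qquad\int_0^1d_Z\di t\le1 .
\]
Hence $y(Z)$ has variation at most $N^C$ in that region. The same applies to $z=y(Y)$.

Call $Z$ a \emph{visitor} if it is tame and $|y(Z_t)|\le N$ at some time. Divide $[0,1]$ into $N^C$ intervals on which the first term above has integral at most $1$. A visitor has $|y|\le3N$ at one of the division points. So visitors have probability at most $N^Cv$.

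Now let $Z,Z'$ be tame. Let $\pi_t$ be a path with at most three straight edges from $y(Z'_t)$ to $y(Z_t)$. Assume that its vertices have the form $y(Z'_t)+S(y(Z_t)-y(Z'_t))+\xi$, with $\xi$ and $S$ fixed and $|S|\le C$. If $f\colon J\to\R^d$ vanishes unless $\pi_t\subset\{|y|\le N\}$, then
\begin{equation}\label{eq:path}
\int_Jf\cdot\frac{\di}{\di t}\big(y(Z_t)-y(Z'_t)\big)\di t
=\beta\int_Jf_d\int_{\pi_t}m\di y_d\di t+O\Big(\int_J|f|\int_{\pi_t}\err\,|\mathrm dy|\di t+\frac{N^C}H\|f\|\Big).
\end{equation}
To see this, replace $\dot Z,\dot Z'$ by the values of $b^{\rho_{k+1}}$, using tameness. Write their difference as the integral of $\nabla b^{\rho_{k+1}}$ along $\pi_t$. Then apply Lemma~\ref{lemma:average} at each point of each edge, noting that the edge vectors have variation at most $N^C$, and use \eqref{eq:almost1D}.

The kernels that arise below are dominated by
\[
\Psi^*_t(y)=\one_{\{|y|\le N\}}\Big(\Phi_t(y)+e^{-p}+\sum_{c\in\{0,z\}}\big(w(y-c)+\Phi_t(y)+e^{-p}\big)|y-c|^{1-d}\Big).
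\]
Outside $B_{N^{-5}}(c)$, the term with index $c$ is at most $C\Psi_t+N^C/H$. By tameness and \eqref{eq:almost1D}, we have $\int_J\int_{B_a(c)}\err\di y\di t\le CN^4a^d$ for all $0<a\le N$. Therefore
\begin{equation}\label{eq:Psistar}
\int_J\int\Psi^*_t\,\err\di y\di t\le C(\cE+1/N).
\end{equation}

\medskip
\textbf{Step 2: The third particle.}
Let $s=1$ if $\beta>0$ and $s=-1$ otherwise. Let $\Theta(t)$ be the value at $y=y(Z_t)$ of one of the functions
\[
a^{1-d}w(y/a),\qquad a^{1-d}w((y-z)/a),\qquad\Phi^\pm_t(y).
\]
We claim that there is $F_Z\ge0$ such that, for all $t<t'$ in $J$,
\begin{equation}\label{eq:onesided}
s\big(\Theta(t')-\Theta(t)\big)\le\int_t^{t'}F_Z+\frac{N^C}H\one_{\{Z\text{ is a visitor}\}},\qquad\EE_*\int_JF_Z\lessapprox v(\cE+1/N).
\end{equation}
We differentiate $\Theta$ and apply \eqref{eq:path} to each term, always with $\|f\|\le N^C$. We choose the paths so that the term containing $\beta$ is zero or has the sign of $-s$, and we let $F_Z$ be the sum of the terms containing $\err$. By \eqref{eq:Psistar}, it suffices to check that $\EE_*F_Z\lessapprox v\int\Psi^*_t\err\di y$.

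For straight paths we use the following consequence of a change of variables. If $\varpi\ge0$ is supported in $B_\lambda$, then
\begin{equation}\label{eq:ray}
\int\varpi(y)\int_{[0,y]}\err\,|\mathrm d\tilde y|\di y\le C\lambda^d\int\Big(\sup_{\sigma\ge1}\varpi(\sigma y)\Big)|y|^{1-d}\,\err(y)\di y .
\end{equation}

For $a^{1-d}w(y/a)$ take the segment $[0,y]$. The sign is right because $y_d\,\partial_dw(y/a)\le0$. We apply \eqref{eq:ray} with $\lambda=Cpa$ and $\varpi=a^{-d}(w(y/a)+e^{-p})\one_{B_\lambda}$, and obtain the kernel $Cvp^d\Psi^*_t$. For $a^{1-d}w((y-z)/a)$ use $[z,y]$ in the same way.

The derivative of $\Phi^\pm_t$ has three terms. When it falls on $\psi(\mp y_d)$, use $[0,y]$. The sign is right since this factor is nonincreasing in $|y_d|$. The weight is supported in $B_{Cp}$ and is at most $C(w(y)+e^{-p})$, so \eqref{eq:ray} applies as before.

When the derivative falls on $\psi(\pm(y_d-z_d))$, use $[z,y]$, which again gives the right sign. The weight is supported in $B_{Cp}(z)$ and is at most $C(w(y')w(y_d-z_d)+e^{-p})$. By log-concavity, $|z'|\le2$ and \eqref{eq:column}, this is at most $C(\Phi_t+e^{-p})$ at every point of the segment. So \eqref{eq:ray}, centered at $z$, gives the kernel $Cvp^d\Psi^*_t$.

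When the derivative falls on $w(y')$, we have $f_d=0$ and $|f|\le C(w(y')+e^{-p})w(D(y))$, with $|y'|\le Cp$. We use the path
\[
0\to\xi\to(\xi',y_d)\to y,
\]
and average over $\xi\in B_1$. Denote the points of the path by $\tilde y$. By \eqref{eq:bootstrap}, $\EE_*|f|\lessapprox v$.
\begin{itemize}
\item The averaged length measure of the first edge has density at most $C|\tilde y|^{1-d}\one_{B_1}$. This gives a kernel $\lessapprox v\Psi^*_t$.
\item For the second edge the density is bounded, and is supported where $|\tilde y'|\le1$ and $D(\tilde y)\le\max\{1,D(y)\}$. If $D(\tilde y)\le1$, then $\Phi_t(\tilde y)\ge1/4$. If $D(\tilde y)>1$, the points $y$ with $D(y)\ge D(\tilde y)$ contribute at most $Cvp^dw(D(\tilde y))$ to $\EE_*|f|$. In both cases the kernel is $\lessapprox v\Phi_t$.
\item On the third edge $\tilde y=((1-\sigma)\xi'+\sigma y',y_d)$ with $\sigma\in[0,1]$. Its length is at most $Cp$, and $|f|\le C(\Phi_t(\tilde y)+e^{-p})$ by log-concavity. Change variables from $y'$ to $\tilde y'$ if $\sigma\ge1/2$, and from $\xi'$ to $\tilde y'$ otherwise. The kernel is at most $Cvp^d\Psi^*_t$.
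\end{itemize}
This proves \eqref{eq:onesided}.

\medskip
\textbf{Step 3: The pair.}
Apply \eqref{eq:path} to $X$ and $Y$, along the path
\[
0\to\xi\to\xi+z\mp e_d\to z,
\]
and average over $\xi\in B_{1/2}(\pm e_d/2)$. The outer edges have averaged densities at most $C|y-c|^{1-d}\one_{B_1(c)}$, with $c=0,z$. The middle edge has bounded density and lies within distance $1$ of $[0,z]$, where $\Phi_t\ge1/4$. So the total density is at most $C\Psi^*_t$.

By \eqref{eq:Psistar}, $z'$ varies by at most $C(\cE+1/N)$ on $J$. Since $m\le\err/\theta$, the component $z_d$ varies by at most $CN^{1/2}(\cE+1/N)$. Thus the first two inequalities in \eqref{eq:bootstrap} remain strict.

For the third one, suppose first that $\beta\le0$. While $\pm z_d\ge1$, the function $\pm y_d$ is nondecreasing along the path, so $\pm z_d$ increases by at most $C(\cE+1/N)$. Hence $|z_d|\le2$ on $J$, and $\EE_*\Phi_t\le Cp^dv$ by the density bound. If instead $\beta>0$, then $\EE_*\Phi_t\le Cp^dv$ at time $\min J$. By \eqref{eq:onesided} it increases by at most $v$, if $c_0$ is a suitable negative power of $\log N$.

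This closes the continuity argument and proves (i). Since $\int R\le Cp^d$, it also proves (ii).

For (iii), add the endpoints of $J$ to the times $t_a$, and let $D_a$ be the increments of one of the functions $\Theta$. Then
\[
\sum_a|D_a|=2\sum_a(sD_a)_+-s\sum_aD_a\le2\sum_a(sD_a)_++\Theta(\min J)+\Theta(\max J).
\]
We conclude by \eqref{eq:onesided} and (ii), summing over the $O(\log N)$ choices of $\Theta$.
\end{proof}

\section{Stability and its consequences}

Let us first explain what remains to be done. If $X$ and $Y$ separate, Proposition~\ref{prop:oneD} forces an error $c_0$ at each of $n$ scales, whichever matrix $M$ is used. To bound these errors we would like to take $M=M_k$. However, $M$ must stay constant while the pair crosses the scale, and during this time the pair meets many cells of level $k$. A coarser level $j$ avoids the problem, but then all the scales between $j$ and $k$ charge the same martingale increments.

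We therefore choose $j$ by looking at the charge already placed by coarser scales. Where that charge is small, little is counted twice. Where it is large there is exponentially little mass, so a cell of level $j$ is unlikely to end during the crossing.

\subsection{Episodes and weights}

The tree stays fixed until the last lines of Subsection~\ref{subsec:main}. Let $\cS$ be the event that $X,Y$ are tame, $|X_0-Y_0|\le r_{2n}$ and $\sup_t|X_t-Y_t|\ge r_n$. On $\cS$, for $n\le k<2n$, let $s_k$ and $s_k'$ be the first times at which $|X-Y|$ equals $\rho_k/N$ and $N^2\rho_k$ respectively. The intervals $[s_k,s_k']$ are disjoint and do not depend on the tree.

Let $\Lambda$ be a large power of $\log N$, to be chosen. We define weights $W_k(t,x)\ge0$ by induction on $k$, with $W_k=0$ for $k\notin[n,2n)$. Given $W_i$ for $i<k$, set
\[
G_{j,k}=\sum_{j<i<k}W_i .
\]
Let $j_a(t,x)$ be the largest $j\in[0,k)$ with $G_{j,k}(t,x)\ge a\Lambda$, or $0$ if there is none.

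On the event that $\cS$ occurs and $(s_k,X_{s_k})$ is good, we define the \emph{$k$-th episode} as follows. Among the integers in $[j_4(s_k,X_{s_k}),j_2(s_k,X_{s_k})]$, let $j$ be the one divisible by the highest power of $2$. In particular $j=0$ if $0$ is available. Use the notation of Subsection~\ref{subsec:oneD} with $M=M_j(s_k,X_{s_k})$. The episode is \emph{active} on $[s_k,t_k)$, where $t_k$ is the first time $t\ge s_k$ at which one of the following happens:
\begin{itemize}
\item[(a)] $\cE([s_k,t])=c_0$;
\item[(b)] $\sum_{i<k}|W_i(t,X_t)-W_i(s_k,X_{s_k})|\ge\Lambda/2$;
\item[(c)] the box of level $j$ of the point $(s_k,X_{s_k})$ ends.
\end{itemize}
We have $|z|\le1$ at time $s_k$ and $|z|>N$ at time $s_k'$. So Proposition~\ref{prop:oneD} shows that $t_k<s_k'$, and it applies on $[s_k,t_k]$. We set
\[
W_k(t,x)=\EE\Big[\one_{\{\text{episode $k$ is active at time $t$}\}}\,v^{-1}\Psi_t(y(x))\Big].
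\]

The function $W_k$ is right-continuous in $t$. The integrand vanishes unless $|x-X_t|\le N^2\rho_k$, and $v\ge\theta\Gamma\rho_k^d$. Hence
\begin{equation}\label{eq:Lip}
|\nabla W_k|\le N^C/\rho_k,\qquad\text{and so}\qquad\sum_{i<k}|W_i(t,x)-W_i(t,x')|\le1\quad\text{if }|x-x'|\le2N^2\rho_k .
\end{equation}
Suppose that episode $k$ is active at time $t$ and that $|x-X_t|\le2N^2\rho_k$. Then
\begin{equation}\label{eq:local}
M_j(t,x)=M,\qquad|G_{j',k}(t,x)-G_{j',k}(s_k,X_{s_k})|\le\Lambda\quad\text{for all }j'.
\end{equation}
The first statement follows from (c), Lemma~\ref{lemma:frozen}(iii) and the goodness of the starting point. The second follows from (b) and \eqref{eq:Lip}.

The constants in the next two lemmas do not depend on $\Lambda$.

\begin{lemma}\label{lemma:bounded}
There is $\Lambda_0\lessapprox1$ such that $W_k\le\Lambda_0$ for all $k$.
\end{lemma}

\begin{proof}
Fix $(t,x)$ and consider the episodes that contribute to $W_k(t,x)$. By \eqref{eq:local}, the interval from which their level $j$ was chosen contains $j_3(t,x)$. Hence either $j=0$, or $j$ is obtained by rounding $j_3(t,x)$ up or down to a multiple of some power of $2$. There are thus at most $C\log N$ possible values of $j$. Each of them determines the frame, again by \eqref{eq:local}. So we may fix $L$ and $v$.

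The terms $R(y)$ and $R(y-z)$ contribute at most $2\int R\le Cp^d$, because $X$ and $Y$ have compression $\Gamma$. It remains to show that the episodes with $\Phi_t(y(x))\ne0$ have probability $\lessapprox v$.

For these episodes $|y'(x)|\le Cp$. Those with $|y_d(x)|\le p$ have probability at most $Cp^dv$. By symmetry it suffices to treat those with $y_d(x)>p$, which satisfy $z_d\ge y_d(x)-p$. Divide them into $Cp^{d-1}$ classes, in each of which $y'(x)$ ranges over a set of diameter $1$.

Fix one episode in a class, with $y_d(x)=h$. Take any member of the same class with $y_d(x)\le h$. In the coordinates of the fixed episode, its position $X_t$ has $|y'|\le1$ and $0\le y_d\le z_d$. There the function $\Phi_t$ of the fixed episode is at least $1/2$. By Proposition~\ref{prop:oneD}(ii), these members have probability $\lessapprox v$. We conclude by letting $h$ approach its supremum over the class.
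\end{proof}

\begin{lemma}\label{lemma:sparse}
There is $\lambda=(\log N)^{-C}$ such that, for all $j,t,x$ and all $r\ge r_j$,
\[
\PP\Big(X\text{ is tame},\ \dist_{\T^d}(X_t,x)\le r,\ \sum_{i>j}W_i(t,X_t)\ge\Lambda\Big)\le Ce^{-\lambda\Lambda}\,\Gamma r^d .
\]
\end{lemma}

\begin{proof}
Let $G=\sum_{i>j}W_i(t,\cdot)$ and $\phi=\exp(-\dist_{\T^d}(\cdot,x)/r)$. If $\lambda\le\min\{1,1/\Lambda_0\}$, then by telescoping
\[
e^{\lambda G}\le1+2\lambda\sum_{k>j}e^{\lambda G_{j,k}}W_k .
\]
By \eqref{eq:Lip}, the function $\phi e^{\lambda G_{j,k}}$ varies by a bounded factor on balls of radius $N^2\rho_k$. Fubini's theorem and Proposition~\ref{prop:oneD}(ii) then give
\[
\EE_*\big[(\phi e^{\lambda G_{j,k}}W_k)(Z_t)\big]\lessapprox\EE\big[\one_{\{\text{episode $k$ is active at time $t$}\}}(\phi e^{\lambda G})(X_t)\big].
\]
At most one episode is active at time $t$, and only when $X$ is tame. So the right-hand sides add up to at most $\EE_*[(\phi e^{\lambda G})(Z_t)]$, which is finite. If $\lambda$ is a suitable negative power of $\log N$, we can absorb this term and obtain
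\[
\EE_*\big[(\phi e^{\lambda G})(Z_t)\big]\le2\EE_*\phi(Z_t)\le C\Gamma r^d .
\]
The claim follows from Markov's inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{subsec:main}

We take $\Lambda$ so large that $\Lambda\ge\ell\Lambda_0$ and $e^{-\lambda\Lambda}\le T/H^2$. One more condition appears in Step 1. At the starting point of an episode, $G_{j,k}\le4\Lambda+\Lambda_0$, and also $G_{j,k}\ge2\Lambda$ if $j\ge1$. So at the points considered in \eqref{eq:local},
\begin{equation}\label{eq:window}
G_{j,k}(t,x)\le6\Lambda,\qquad\text{and}\qquad G_{j,k}(t,x)\ge\Lambda\quad\text{if }j\ge1 .
\end{equation}
Let $n_a,n_b,n_c$ be the expected numbers of episodes that end because of (a), (b), (c).

\medskip
\textbf{Step 1: Estimate of $n_b$.} We have
\[
n_b\le\frac2\Lambda\sum_i\EE\sum_k|W_i(t_k,X_{t_k})-W_i(s_k,X_{s_k})|,
\]
where the inner sum runs over the episodes that are defined. Write $W_i$ as an expectation over an independent copy of $(X,Y)$, and fix the $i$-th episode of that copy. The original curve $X$ now plays the role of $Z$, and the intervals $[s_k,t_k]$ are disjoint. Proposition~\ref{prop:oneD}(iii) controls the increments inside the fixed episode, and (ii) controls the jumps at its two ends. Hence each $i$ contributes $\lessapprox\PP(\cS)$, with a constant independent of $\Lambda$. We fix $\Lambda$ so that
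\begin{equation}\label{eq:nb}
n_b\le\tfrac12\,n\,\PP(\cS).
\end{equation}

\medskip
\textbf{Step 2: Estimate of $n_c$.}
Suppose that episode $k$ ends because of (c). Since $t_k<1$, we have $j\ge1$, and a cut of some level $1\le i\le j$ occurs at time $t_k$. The starting point is good, so the corresponding clock has advanced by at least $T/H$. Meanwhile $X$ stays in its box of level $i$. Using \eqref{eq:window}, we get
\[
\frac TH\le C\int_0^1\one_{\{\sum_{i'>j}W_{i'}(t,X_t)\ge\Lambda\}}\,m_{Cr_{i-1}}(t,X_t)\di t .
\]
For fixed $i$ and $j$, Lemma~\ref{lemma:sparse} and Fubini's theorem bound the expectation of this integral, over tame $X$, by $Ce^{-\lambda\Lambda}\Gamma K$. Summing over $i,j,k$ gives
\begin{equation}\label{eq:nc}
n_c\le Cn^3\,\Gamma K/H\le1 .
\end{equation}

\medskip
\textbf{Step 3: Estimate of $n_a$.}
Let $\cE_k=\cE([s_k,t_k])$ if episode $k$ is defined, and $\cE_k=0$ otherwise. Then $n_a\le c_0^{-1}\sum_k\EE\,\cE_k$.

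We begin with the term $g_{k+1}$ in \eqref{eq:err}. For fixed $y$ with $|y|\le N$, apply Proposition~\ref{prop:rankone}(ii) with
\[
\zeta=X+\rho_kL^{-1}y,\qquad f(t)=\one_{[s_k,t_k)}(t)\Psi_t(y),\qquad\max\{j,1\}\le i\le k .
\]
Here $\|f\|\le N^C$, because $z$ has variation at most $N^C$. If $j=0$, the remaining term is $g_1=\Omega_0$. If $j\ge1$, the episode lies in the interval of one box of level $j$, and Lemma~\ref{lemma:frozen}(i) gives $\int_{s_k}^{t_k}g_j(t,\zeta_t)\di t\le CTH^{2d}\le1/H$. In both cases,
\[
\int_{s_k}^{t_k}\!\!\int\Psi_t\,g_{k+1}\di y\di t\le\sum_{i=j}^k\int_{s_k}^{t_k}\!\!\int\Psi_t\,\Omega_i\di y\di t+\frac{N^C}H .
\]

Let $i_k(t,x)$ be the least $i\ge0$ with $G_{i,k}(t,x)\le6\Lambda$. By \eqref{eq:window} and \eqref{eq:local}, we have $j\ge i_k(t,x)$ and $M=M_j(t,x)$ at all points involved in $\cE_k$. Moreover $\di y=\Gamma v^{-1}\di x$, and $W_k\ast\eta_{\rho_{k+1}}\le W_k+N^C/H$ by \eqref{eq:Lip}. Taking expectations, we find
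\begin{equation}\label{eq:charge}
\EE\,\cE_k\le\Gamma\iint W_k\sum_{i=i_k}^k\Omega_i\di x\di t+\frac{2\Gamma}\theta\int W_k\diam^2\{\widehat M_i:i_k\le i\le k+\ell\}\di\mu+\frac{N^C}H .
\end{equation}

Now fix $(t,x)$. Divide the levels $0,\dots,3n$ into consecutive blocks, on each of which $\sum_iW_i(t,x)$ lies in $(6\Lambda,7\Lambda]$. The last block is allowed a smaller sum. All the other blocks contain at least $\ell$ levels, by Lemma~\ref{lemma:bounded}. Hence $[i_k,k+\ell]$ is contained in the block of $k$ together with its two neighbours. Therefore
\[
\sum_kW_k\sum_{i=i_k}^k\Omega_i\le14\Lambda\sum_i\Omega_i,\qquad
\sum_kW_k\diam^2\{\widehat M_i:i_k\le i\le k+\ell\}\le21\Lambda\,\mathcal V .
\]
Summing \eqref{eq:charge} over $k$ and using Lemma~\ref{lemma:square}, we conclude that
\begin{equation}\label{eq:na}
n_a\lessapprox\Gamma\sum_i\iint\Omega_i\di x\di t+\Gamma KN^{1/2}+1 .
\end{equation}

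\medskip
\textbf{Step 4: Conclusion.}
On $\cS$, for each of the $n$ values of $k$, either $(s_k,X_{s_k})$ is not good, or episode $k$ ends for one of the three reasons. We now average over the tree. The points $(s_k,X_{s_k})$ are independent of it, so \eqref{eq:good} applies to them. By \eqref{eq:nb}, \eqref{eq:nc}, \eqref{eq:na} and Proposition~\ref{prop:rankone}(i),
\[
\tfrac12\,n\,\PP(\cS)\lessapprox n^2H^{-1/4}+1+\Gamma KN^{1/2}.
\]
Since $N\lessapprox n$, this gives $\PP(\cS)\lessapprox(1+\Gamma K)N^{-1/2}$. Finally, $\PP(|X_0-Y_0|>r_{2n})\le\delta^{1/2}$ by \eqref{eq:HP}. So the probability in \eqref{eq:main} is at most $\PP(\cS)+1/N+\delta^{1/2}$.\qed

\subsection{Mixing, regularity and uniqueness}

\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
Let $x$ be uniform in $\T^d$ and let $x'$ be uniform in $B_\eps(x)$. Follow both points backwards from time $1$. We obtain two integral curves of $-b_{1-t}$, with compression $\Gamma^2$, that satisfy \eqref{eq:HP} with $\delta=\eps$.

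With probability at least $\kappa$, exactly one of the two curves ends in $A$. In that case either their endpoints are at distance at least $\eps^{1/5}$, or the first endpoint is within $\eps^{1/5}$ of $\partial A$. Theorem~\ref{thm:main} gives
\[
\kappa\le C(1+\Gamma^2K)\,\omega(\eps)+4\Gamma^2\eps^{1/5},
\]
and the claim follows for small $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regularity}]
Let $\eps\le e^{-3}$. Take $x$ uniform and $x'-x$ independent of it, with density $\eta_\eps$. By Jensen's inequality,
\[
\|u_t\ast\eta_\eps-u_t\|_{L^2}^2\le\EE\,|u_0(X_t^{-1}x)-u_0(X_t^{-1}x')|^2 .
\]
Compare $u_0$ with $u_0\ast\eta_\lambda$, where $\lambda=\eps^{1/10}$. The latter has Lipschitz constant at most $C\|u_0\|_{L^\infty}/\lambda$. Applying Theorem~\ref{thm:main} to the backward trajectories, we get
\[
\|u_t\ast\eta_\eps-u_t\|_{L^2}^2\le C\Gamma\|u_0\ast\eta_\lambda-u_0\|_{L^2}^2+C\|u_0\|_{L^\infty}^2\big(\eps^{1/5}+(1+\Gamma^2K)\,\omega(\eps)\big).
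\]
We integrate against $\di\eps/(\eps|\log\eps|^\kappa)$. The substitution $\lambda=\eps^{1/10}$ multiplies this measure by a constant, and $\omega$ is integrable because $\kappa>1/2$. The range $\eps>e^{-3}$ contributes at most $C\|u_0\|_{L^\infty}^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:beyond}]
The assumption gives $\|b-b^r\|_{L^1}=O(r|\log r|^\alpha)$ and $\|\nabla b^r\|_{L^1}=O(|\log r|^\alpha)$. Let $X,Y$ be random integral curves of $b$, with bounded compression and $X_0=Y_0$. For small $r$ they satisfy \eqref{eq:HP} for the field $b^r$, with $\delta=r^{1/2}$. Since $|\log r|^\alpha\,\omega(r^{1/2})\to0$, Theorem~\ref{thm:main} shows that $X=Y$ almost surely. This proves the first claim.

For the second we use the superposition principle \cite{AC14}. It states that a weakly continuous solution of the continuity equation by probability measures, with $b\varrho\in L^1$, is the family of time marginals of a random integral curve of $b$. Given two bounded nonnegative solutions with the same datum, we normalize their common mass to $1$; if this mass is zero there is nothing to prove. We couple the two random curves so that they start at the same point. Then they coincide, and so do the solutions.
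\end{proof}

\begin{thebibliography}{99}

\bibitem{Al93} G. Alberti, \emph{Rank one property for derivatives of functions with bounded variation}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{123} (1993), 239--274.

\bibitem{A04} L. Ambrosio, \emph{Transport equation and Cauchy problem for $BV$ vector fields}, Invent. Math. \textbf{158} (2004), 227--260.

\bibitem{ABRV26} L. Ambrosio, S. Bianchini, F. Renzi and F. Vitillaro, \emph{Non-branching properties of regular Lagrangian flows and well posedness of the continuity equation in the class of nonnegative solutions}, arXiv:2610.17129.

\bibitem{AC14} L. Ambrosio and G. Crippa, \emph{Continuity equations and ODE flows with non-smooth velocity}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{144} (2014), 1191--1244.

\bibitem{ASW23} R. Ayoush, D. Stolyarov and M. Wojciechowski, \emph{Alberti's type rank one theorem for martingales}, arXiv:2307.11381.

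\bibitem{BB20} S. Bianchini and P. Bonicatto, \emph{A uniqueness result for the decomposition of vector fields in $\R^d$}, Invent. Math. \textbf{220} (2020), 255--393.

\bibitem{Bo01} F. Bouchut, \emph{Renormalized solutions to the Vlasov equation with coefficients of bounded variation}, Arch. Ration. Mech. Anal. \textbf{157} (2001), 75--90.

\bibitem{BC26} A. Bou-Rabee and W. Cooperman, \emph{Superexponential mixing with shears and rotations}, arXiv:2612.03858.

\bibitem{Br03a} A. Bressan, \emph{A lemma and a conjecture on the cost of rearrangements}, Rend. Sem. Mat. Univ. Padova \textbf{110} (2003), 97--102.

\bibitem{Br03b} A. Bressan, \emph{An ill posed Cauchy problem for a hyperbolic system in two space dimensions}, Rend. Sem. Mat. Univ. Padova \textbf{110} (2003), 103--117.

\bibitem{BCDJ26} E. Bru\'e, M. Colombo, G. De Philippis and C. J. P. Johansson, \emph{Regularity estimates in transport equations via heat flow and quantitative differentiation}, arXiv:2607.13751.

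\bibitem{BN21} E. Bru\'e and Q.-H. Nguyen, \emph{Sharp regularity estimates for solutions of the continuity equation drifted by Sobolev vector fields}, Anal. PDE \textbf{14} (2021), 2539--2559.

\bibitem{C23} W. Cooperman, \emph{Exponential mixing by shear flows}, SIAM J. Math. Anal. \textbf{55} (2023), 7513--7528.

\bibitem{CDL08} G. Crippa and C. De Lellis, \emph{Estimates and regularity results for the DiPerna-Lions flow}, J. Reine Angew. Math. \textbf{616} (2008), 15--46.

\bibitem{DPR16} G. De Philippis and F. Rindler, \emph{On the structure of $\mathcal A$-free measures and applications}, Ann. of Math. \textbf{184} (2016), 1017--1039.

\bibitem{DPL89} R. J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. \textbf{98} (1989), 511--547.

\bibitem{HSSS18} M. Had\v{z}i\'c, A. Seeger, C. K. Smart and B. Street, \emph{Singular integrals and a problem on mixing flows}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire \textbf{35} (2018), 921--943.

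\bibitem{HS25} L. Huysmans and A. R. Said, \emph{Mixing estimates for passive scalar transport by $BV$ vector fields}, arXiv:2504.03023.

\bibitem{L18} F. L\'eger, \emph{A new approach to bounds on mixing}, Math. Models Methods Appl. Sci. \textbf{28} (2018), 829--849.

\bibitem{NTV03} F. Nazarov, S. Treil and A. Volberg, \emph{The $Tb$-theorem on non-homogeneous spaces}, Acta Math. \textbf{190} (2003), 151--239.

\bibitem{Y22} J. Yang, \emph{Construction of maximal functions associated with skewed cylinders generated by incompressible flows and applications}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire \textbf{39} (2022), 793--818.

\end{thebibliography}

\end{document}
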